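\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\fl}{\mathfrak l}
\newcommand{\sv}{\mathsf v}
\newcommand{\sw}{\mathsf w}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rsum}{\sideset{}{^{\rm reg}}\sum}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Affine Toda equations with opposite sign\\ and their connection formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

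\begin{abstract}
We study the Toda equation with opposite sign on $\C^{\ast}$ attached to an arbitrary affine Dynkin diagram. Its real solutions are parametrized by a closed alcove. For every point of the alcove we determine the behaviour of the solution at $0$ up to an error which tends to zero, and its leading term at $\infty$. In the interior, the constant term at $0$ is a regularized sum over the positive affine roots. This proves a formula predicted by Fateev for the types $ADE$, and extends it to all types. On the walls, the constant is replaced by explicit polynomials in $\log|z|$. The main tools are a representation by non-negative matrices and an argument of Bohr--Mollerup type.
\end{abstract}

\section{Introduction}

Let $V$ be a Euclidean space of dimension $\ell$, spanned by vectors $\alpha_0,\ldots,\alpha_\ell$. We put $\alpha^\vee:=2\alpha/|\alpha|^2$, and we assume that $(\ip{\alpha_i^\vee}{\alpha_j})$ is a Cartan matrix of affine type, twisted or not. Our subject is the following equation for $\varphi:\C^\ast\to V$:
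\begin{equation}\label{toda}
 \partial_z\partial_{\bar z}\varphi=\sum_{i=0}^{\ell}e^{\ip{\alpha_i}{\varphi}}\,\alpha_i^\vee .
\end{equation}
Other positive coefficients can be absorbed by translating $\varphi$ and rescaling $z$. In type $A_{n-1}^{(1)}$, with $\varphi=2(w_1,\ldots,w_n)$ and $\sum w_i=0$, it is the $tt^\ast$-Toda equation of Cecotti and Vafa:
\begin{equation}\label{todaA}
 2\partial_z\partial_{\bar z}w_i=e^{2(w_i-w_{i-1})}-e^{2(w_{i+1}-w_i)}\qquad(i\in\Z/n\Z).
\end{equation}

T. Mochizuki \cite{Mo} classified all real solutions of (\ref{todaA}) by parabolic weights, which fill a closed simplex. He described each solution near $0$ and $\infty$ up to a bounded error. Finer information was found by McCoy, Tracy and Wu \cite{MTW} for $n=2$, and by Tracy and Widom \cite{TW} for a subfamily of solutions. Guest, Its and Lin \cite{GIL} treated every $n$ under the symmetry $w_i+w_{n+1-i}=0$. They computed the behaviour at $\infty$, and the constant term at $0$ for weights in the interior. For weights on the boundary they did so for $n=4$ \cite{GIL3}. For the boundary point coming from the projective space and its relation with the Gamma class, see \cite{Ir} and \cite{Gu}.

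Less is known in the other types. Guest and Ho \cite{GH} computed the Stokes data of local solutions in the untwisted cases, and expected that an alcove parametrizes the global ones. Earlier, Fateev \cite[\S4]{Fa} had predicted connection formulas for $ADE$, as the semi-classical limit of formulas in quantum field theory. We know of no proof of them for the types $D$ and $E$.

In this paper we treat all affine types and all solutions, with no symmetry assumption. The solutions $\varphi_a$ correspond to the points $a$ of the closed alcove $\cA=\{a\,|\,\ip{\alpha_i}{a}\le1\ (\forall i)\}$ (Theorem \ref{thm:class}). Our main result is that, as $z\to0$,
\begin{equation}\label{main}
 \varphi_a=-a\log|z|^2+\rsum_{b(a)>0}\bar b^\vee\log b(a)
 +\sum_{b(a)=0}\bar b^\vee\log\frac{\hgt(b)}{-\log|z|^2}+o(1).
\end{equation}
Here $b$ runs through the positive real affine roots, viewed as affine functions on $V$, and the first sum is zeta-regularized (\S\ref{sec:pre}). In the untwisted cases, for $a$ in the interior, this reads
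\begin{equation}\label{fateev}
 \varphi_a=-2a\log\frac{|z|}{h}-\sum_{\alpha>0}\alpha^\vee
 \log\frac{\Gamma\bigl(\ip{\alpha}{\rho-a}/h\bigr)}{\Gamma\bigl(1-\ip{\alpha}{\rho-a}/h\bigr)}+o(1),
\end{equation}
where $h$ is the Coxeter number and $\rho$ is half the sum of the positive coroots. For $ADE$ it is formula (65) of \cite{Fa}. The interior is treated in Theorem \ref{thm:int}. On the walls, Theorem \ref{thm:wall} gives more than (\ref{main}), namely all the logarithmic corrections. This refines the estimates of \cite{Mo} and \cite{GIL} already for (\ref{todaA}); see \S\ref{sec:ex}. Theorem \ref{thm:inf} expresses the leading term at $\infty$ through the fundamental characters.

\begin{rem}
The classification should also follow from a Kobayashi-Hitchin correspondence, as in \cite{Mo}, and it may be known to experts. We include a direct proof because we need its uniform estimates. For the constant solution, (\ref{fateev}) is an identity among values of $\Gamma$, which Cohen-Aptel \cite{CA} verified case by case.
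\end{rem}

\begin{rem}
Fateev also attaches an amplitude at $\infty$ to each mass. We determine only the amplitudes of the masses below a certain multiple $(<2)$ of the lightest mass which occurs. In type $A$, \cite{GIL} contains more in this respect. We do not discuss integral structures.
\end{rem}

The proof of (\ref{main}) goes as follows. We regard $z$ and $\bar z$ as independent positive variables, and compare the restrictions of one flat section to the two axes. This idea comes from the ODE/IM correspondence \cite{LZ}, \cite{MRV}. We work in a representation in which the generators are non-negative matrices, and we single out the section by positivity. Positivity also shows that its connection coefficients are log-convex in $a$. The affine Weyl group, acting by the Miura-type gauge transformations (see \cite{MV}), supplies difference equations. These two properties determine the coefficients, as in the theorem of Bohr and Mollerup. We then reach the walls by a uniform comparison with Kostant's solution of the open Toda lattice \cite{Ko2}.

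Part I (\S\ref{sec:pre}--\ref{sec:class}) contains the classification. Part II contains the connection formulas: at $0$ in \S\ref{sec:int}--\ref{sec:wall}, and at $\infty$ in \S\ref{sec:inf}.

\part{}

\section{Preliminary}\label{sec:pre}

\subsection{Affine roots}

Let $\sum n_i\alpha_i=0$ be the relation with coprime positive integers $n_i$, and put $h:=\sum n_i$. We set
\[
 p_i(a):=1-\ip{\alpha_i}{a},\qquad \sigma_i(a):=a+p_i(a)\alpha_i^\vee .
\]
Thus $\cA=\{p_i\ge0\ (\forall i)\}$, and $\sigma_i$ is the reflection in the wall $p_i=0$. Its linear part is denoted by $s_i$. Let $\widehat W$ and $W$ be the groups generated by the $\sigma_i$ and by the $s_i$. The real affine roots are the functions $p_i\circ w$ $(w\in\widehat W)$. We write such a root as $b(a)=\hgt(b)-\ip{\bar b}{a}$. Let $R_+$ be the set of those which are positive on the interior $\cA^\circ$. We use the following standard facts \cite[Chapters 3, 5, 6]{Kac}.

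\begin{itemize}
\item The vectors $\bar b$ form an irreducible root system $\Phi$, possibly non-reduced, with Weyl group $W$. The set $\Phi_s$ of its shortest roots is one $W$-orbit. It spans $V$ and contains some $\alpha_i$.
\item For $\alpha\in\Phi$, the roots $b\in R_+$ with $\bar b=\alpha$ form a progression $b_\alpha+kd_\alpha$ $(k\in\Z_{\ge0})$, where $d_\alpha=d_{-\alpha}>0$ is a constant.
\item $\sigma_i$ permutes $R_+\setminus\{p_i\}$. If $w=\sigma_{i_N}\cdots\sigma_{i_1}$ is reduced, each $b=p_{i_k}\circ\sigma_{i_{k-1}}\cdots\sigma_{i_1}$ is positive, and $b\circ w^{-1}$ is negative.
\item The translations in $\widehat W$ form a lattice $L$ commensurable with the coroot lattice.
\item For $a\in\cA$ put $J:=\{j\,|\,p_j(a)=0\}$. Then $b\mapsto\bar b$ identifies $\{b\in R_+\,|\,b(a)=0\}$ with the positive system $\Phi_J^+$ of the finite root system with basis $\{\alpha_j\}_{j\in J}$.
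\end{itemize}

\subsection{Regularized sums}

We define $\sum^{\rm reg}c_b\log b(a)$ as the derivative at $y=0$ of the continuation of $-\sum c_b\,b(a)^{-y}$. It does not depend on any ordering of the terms. By Lerch's formula, a progression with $b,d>0$ contributes
\begin{equation}\label{lerch}
 \rsum_{k\ge0}\log(b+kd)=\Bigl(\frac12-\frac bd\Bigr)\log d-\log\Gamma\Bigl(\frac bd\Bigr)+\frac12\log2\pi .
\end{equation}
For $a\in\cA$ we set
\[
 B(a):=\rsum_{b\in R_+,\ b(a)>0}\bar b^\vee\log b(a)\in V.
\]
For $a\in\cA^\circ$, the constants in (\ref{lerch}) cancel between $\alpha$ and $-\alpha$, so that
\begin{equation}\label{Bexp}
 B(a)=-\sum_{\alpha\in\Phi}\alpha^\vee\Bigl(\frac{b_\alpha(a)}{d_\alpha}\log d_\alpha+\log\Gamma\Bigl(\frac{b_\alpha(a)}{d_\alpha}\Bigr)\Bigr).
\end{equation}
In the untwisted cases $d_\alpha=h$, and $b_\alpha(a)=h-b_{-\alpha}(a)=\ip{\alpha}{\rho-a}$ for $\alpha>0$. Since $\sum_{\alpha>0}\ip{\alpha}{y}\alpha^\vee=hy$ for $y\in V$, the expression (\ref{Bexp}) is the constant term in (\ref{fateev}).

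\section{Classification of the solutions}\label{sec:class}

\subsection{Statement}

We put $\cU(\varphi):=\sum 2|\alpha_i|^{-2}e^{\ip{\alpha_i}{\varphi}}$, so that the right hand side of (\ref{toda}) is $\nabla\cU(\varphi)$. The function $\cU$ is proper with positive definite Hessian. Let $\varphi_\ast$ be its minimum point. Throughout, $t:=\log|z|^2$.

\begin{thm}\label{thm:class}
Any solution $\varphi$ of (\ref{toda}) on $\C^\ast$ depends only on $|z|$, and tends to $\varphi_\ast$ exponentially fast as $|z|\to\infty$. The limit $a=-\lim_{z\to0}\varphi/t$ exists. The map $\varphi\mapsto a$ is a homeomorphism from the set of the solutions, with the topology of locally uniform convergence, onto $\cA$.
\end{thm}

The solution corresponding to $a$ is denoted by $\varphi_a$. In particular $\varphi_0=\varphi_\ast$.

\subsection{A priori estimate}

\begin{lem}\label{lem:apriori}
There exists $C$, depending only on the $\alpha_i$, with the following properties. A solution on a closed disc of radius $R$ satisfies $\cU(\varphi)\le C(1+R^{-2})$ at the centre. A solution on $\C^\ast$ satisfies $|z|^2\,\cU(\varphi)\le Ct^{-2}$ for $t\le-1$.
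\end{lem}

\begin{proof}
We use Ahlfors' argument. Suppose that $f>0$ on the closed disc $|z|\le R$, and that $\Delta\log f\ge cf$ wherever $f>K$. The function $g=8R^2(R^2-|z|^2)^{-2}$ satisfies $\Delta\log g=g$. At a maximum point of $f/g$ we have $f\le K$ or $cf\le g$. Hence $f(0)\le\max\{K,8/(cR^2)\}$.

As $\sum n_i\alpha_i=0$, one of the numbers $e^{\ip{\alpha_i}{\varphi}}$ is at most $1$, and the remaining $\ell$ coroots are linearly independent. So $|\nabla\cU|\ge c'\,\cU$ wherever $\cU>K$, for suitable constants. Because $\log\cU$ is convex, we get
\[
 \Delta\log\cU(\varphi)\ge4|\nabla\cU(\varphi)|^2/\cU(\varphi)\ge c\,\cU(\varphi)
\]
there. This gives the first claim. In the coordinate $\log z$, the function $f=|z|^2\cU(\varphi)$ satisfies $\Delta\log f\ge cf$ wherever $f>K|z|^2$. We obtain the second claim from the disc of radius $|t|/4$ in this coordinate, on which $|z|^2\le e^{t/2}$.
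\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}

We use Kato's inequality $\Delta|\xi|\ge\ip{\xi}{\Delta\xi}/|\xi|$. Since $\cU$ is convex, it shows that the distance between two solutions is subharmonic.

\paragraph{Radial symmetry}
By Lemma \ref{lem:apriori}, $\varphi$ is bounded on $|z|\ge1$. Hence $\Delta|\varphi-\varphi_\ast|\ge m^2|\varphi-\varphi_\ast|$ there, for some $m>0$. Comparison with the Bessel function $I_0$ on discs of radius $|z|-1$ gives the exponential decay.

For $t\le-1$ we have $\ip{\alpha_i}{\varphi}\le|t|+C$ for all $i$, and so $\varphi=O(|t|)$. The Fourier coefficients $\varphi^{(k)}(t)$ with respect to $\arg z$ satisfy $|(4\partial_t^2-k^2)\varphi^{(k)}|\le C$. For $k\ne0$ the maximum principle gives $|\varphi^{(k)}(t)|\le|\varphi^{(k)}(-1)|+C/k^2$. Thus $\varphi$ differs from its angular mean by a function bounded near $0$. The distance between $\varphi$ and any rotation of $\varphi$ is then subharmonic on $\C^\ast$, bounded, and tends to $0$ at $\infty$. So it vanishes.

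\paragraph{The slope}
The equation becomes $\varphi''=\sum e^{y_i}\alpha_i^\vee$, where $y_i:=\ip{\alpha_i}{\varphi}+t$ and the prime is $d/dt$. By Lemma \ref{lem:apriori}, $\varphi'$ has a limit $-a$ at $-\infty$, and
\begin{equation}\label{unif}
 e^{y_i}\le Ct^{-2},\qquad|\varphi'+a|\le C|t|^{-1},\qquad e^{y_i}\le C|t|^Ce^{p_i(a)t}\qquad(t\le-1),
\end{equation}
with $C$ independent of the solution. Indeed, $y_i'\to p_i(a)$ and $y_i$ is bounded above, so $a\in\cA$. The third estimate follows by integrating the second.

If two solutions have the same $a$, their distance is a convex function of $t$. It is $o(|t|)$ at $-\infty$ and tends to $0$ at $+\infty$, so it vanishes. By Lemma \ref{lem:apriori}, the set of the solutions is compact in $C^\infty_{\rm loc}$. By (\ref{unif}), $a$ is continuous on it. It remains to show that each $a\in\cA^\circ$ is attained.

\paragraph{Existence}
Let $\varphi_{(N)}$ minimize $\int_{-N}^N\bigl(\frac12|\varphi'|^2+e^t\cU(\varphi)\bigr)dt$ subject to $\varphi(-N)=Na$ and $\varphi(N)=0$. These are solutions on annuli, and they are locally bounded uniformly in $N$. The function $\xi=\varphi_{(N)}+ta$ satisfies
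\[
 \xi''=e^t\bigl(\nabla\cU(\varphi_{(N)})-\nabla\cU(-ta)\bigr)+\sum e^{p_i(a)t}\alpha_i^\vee .
\]
Hence $|\xi|+Ce^{\epsilon t}$ is convex on $[-N,0]$, where $\epsilon=\min p_i(a)>0$ and $C$ is independent of $N$. Its values at both ends are bounded, so $\xi$ is uniformly bounded on $[-N,0]$. A subsequence of $\varphi_{(N)}$ converges to a solution with slope $-a$. \qed

\part{}

\section{The constant term in the interior}\label{sec:int}

\subsection{Statement}

\begin{thm}\label{thm:int}
For $a\in\cA^\circ$ and $0<\epsilon<\min p_i(a)$, we have $\varphi_a=-ta+B(a)+O(e^{\epsilon t})$ as $t\to-\infty$.
\end{thm}

By (\ref{unif}), such an expansion holds with some constant. We have to identify it.

\subsection{A representation by non-negative matrices}

The following is an affine variant of Lusztig's formulas for the adjoint representation in its canonical basis (see \cite{Ge}). Let $\cM$ be the real vector space with basis $\sv_\mu$ $(\mu\in\Phi_s)$ and $\sw_j$ $(\alpha_j\in\Phi_s)$. An element $a\in V$ acts by $a\sv_\mu=\ip{\mu}{a}\sv_\mu$ and $a\sw_j=0$. For $i=0,\ldots,\ell$ we set
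\[
 e_i\sv_\mu:=\begin{cases}\sv_{\mu+\alpha_i}&(\ip{\mu}{\alpha_i^\vee}=-1)\\ \sw_i&(\mu=-\alpha_i)\\0&(\text{otherwise})\end{cases}
 \qquad
 e_i\sw_j:=\begin{cases}|\ip{\alpha_j}{\alpha_i^\vee}|\,\sv_{\alpha_i}&(\alpha_i\in\Phi_s)\\0&(\text{otherwise}).\end{cases}
\]
Note that $|\ip{\mu}{\alpha_i^\vee}|\le1$ for $\mu\in\Phi_s\setminus\{\pm\alpha_i\}$. Let $\iota$ be the involution which exchanges $\sv_\mu$ with $\sv_{-\mu}$ and fixes each $\sw_j$. We put $f_i:=\iota e_i\iota$ and $\Lambda:=\sum e_i$. The $\sv_\mu$-component of $Y\in\cM$ is denoted by $Y_\mu$.

\begin{lem}\label{lem:rep}
We have $[a,e_i]=\ip{\alpha_i}{a}e_i$, $[a,f_i]=-\ip{\alpha_i}{a}f_i$ and $[e_i,f_j]=\delta_{ij}\alpha_i^\vee$. The non-negative matrix $\Lambda$ is irreducible.
\end{lem}

\begin{proof}
Only $[e_i,f_j]=0$ for $i\ne j$ is not immediate. Both $e_if_j$ and $f_je_i$ kill the $\sw_k$, because $\ip{\alpha_j}{\alpha_i^\vee}\le0$. Let $\mu\ne\alpha_j,-\alpha_i$. Then both send $\sv_\mu$ to $\sv_{\mu+\alpha_i-\alpha_j}$ if $\ip{\mu}{\alpha_j^\vee}=1$, $\ip{\mu}{\alpha_i^\vee}=-1$ and $\alpha_i\perp\alpha_j$, and to $0$ otherwise. Let $\mu=\alpha_j$. Then both give $|\ip{\alpha_j}{\alpha_i^\vee}|\sv_{\alpha_i}$ if $\alpha_i\in\Phi_s$. If $\alpha_i\notin\Phi_s$ both give $0$, since $\ip{\alpha_j}{\alpha_i^\vee}=-1$ then implies $\ip{\alpha_i+\alpha_j}{\alpha_j^\vee}\le0$. The case $\mu=-\alpha_i$ follows by applying $\iota$.

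Suppose that a non-empty set of basis vectors spans a $\Lambda$-stable subspace. The subspace is stable under each $e_i$. The set $\Sigma$ of $\mu$ such that $\sv_\mu$ belongs to it is non-empty. If $\mu\in\Sigma$ and $\ip{\mu}{\alpha_i^\vee}<0$, then $s_i\mu\in\Sigma$. Hence $\sum_{\mu\in\Sigma}\ip{\mu}{\alpha_i^\vee}\ge0$, with equality only if $s_i\Sigma=\Sigma$. A positive combination of all the $\alpha_i^\vee$ vanishes, so equality holds for every $i$. Thus $\Sigma=\Phi_s$, and the subspace is $\cM$.
\end{proof}

Let $M$ be the Perron-Frobenius eigenvalue of $\Lambda$. Then $e^{y(\Lambda-M)}\to\psi\psi^\ast$ as $y\to+\infty$, where the vector $\psi$ and the covector $\psi^\ast$ have positive entries and $\psi^\ast\psi=1$.

\subsection{The model equation}

For any $a\in V$ we consider the following equation for $Y:\R_{>0}\to\cM$:
\begin{equation}\label{model}
 \frac{dY}{du}=-\sum_iu^{p_i(a)-1}e_iY.
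\end{equation}
In terms of $\Psi=u^aY$, it is $d\Psi/du=(a/u-\Lambda)\Psi$.

\begin{lem}\label{lem:model}
There are solutions $Y_a=u^{-a}\Psi_a$ $(a\in V)$ with the following properties.
\begin{itemize}
\item[(i)] The entries of $Y_a$ are positive. Any solution with non-negative entries is a multiple of $Y_a$.
\item[(ii)] The logarithm of each entry of $Y_a(u)$ is a convex function of $a$.
\item[(iii)] $\Psi_{\sigma_ia}(u)=\exp\bigl(p_i(a)f_i/u\bigr)\Psi_a(u)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $S_a(u,U)$ $(u<U)$ be the matrix such that $\Psi(u)=S_a(u,U)\Psi(U)$ for all solutions. We have
\[
 S_a(u,U)=u^a\sum_{n\ge0}\sum_{i_1,\ldots,i_n}\Bigl(\int_{u<u_1<\cdots<u_n<U}\prod_ku_k^{p_{i_k}(a)-1}du_k\Bigr)e_{i_1}\cdots e_{i_n}U^{-a}.
\]
Its entries are positive by irreducibility, and log-convex in $a$ by H\"older's inequality.

Write $a=\sum c_i\alpha_i^\vee$ and $f=\sum c_if_i$, so that $[\Lambda,f]=a$. Then $\Theta=e^{Mu}e^{-f/u}\Psi$ satisfies $d\Theta/du=(M-\Lambda+\mathcal R)\Theta$ with $\mathcal R=O(u^{-2})$. The corresponding matrix $T(u,U)$ for $\Theta$ solves
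\[
 T(u,U)=e^{(U-u)(\Lambda-M)}-\int_u^Ue^{(y-u)(\Lambda-M)}\mathcal R(y)T(y,U)\,dy.
\]
The exponentials are bounded and $\mathcal R$ is integrable at $\infty$. So we may let $U\to\infty$ in each term of the Neumann series. The limit is $\Theta_a(u)\psi^\ast$, where $\Theta_a$ is a solution tending to $\psi$. Therefore
\begin{equation}\label{limit}
 \lim_{U\to\infty}e^{-MU}S_a(u,U)=\Psi_a(u)\psi^\ast
\end{equation}
for a non-zero solution $\Psi_a$. It is non-negative, hence positive, and (ii) holds.

Let $\Psi\ne0$ be a non-negative solution. Choose $U\to\infty$ so that $\Psi(U)/|\Psi(U)|$ converges. The limit is not killed by $\psi^\ast$, so (\ref{limit}) shows that $\Psi$ is proportional to $\Psi_a$. This proves (i).

Put $p=p_i(a)$ and $g=\exp(pf_i/u)$. By Lemma \ref{lem:rep},
\[
 \frac{dg}{du}g^{-1}+g\Bigl(\frac au-\Lambda\Bigr)g^{-1}
 =\frac{a+p\alpha_i^\vee}{u}-\Lambda+\frac{p\,(p+\ip{\alpha_i}{a}-1)}{u^2}f_i=\frac{\sigma_ia}{u}-\Lambda .
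\]
Thus $S_{\sigma_ia}(u,U)=g(u)S_a(u,U)g(U)^{-1}$, and (iii) follows from (\ref{limit}).
\end{proof}

\subsection{The connection coefficients}

The entries of $Y_a$ decrease in $u$. We set
\[
 Q_\mu(a):=\lim_{u\to0}Y_a(u)_\mu\in(0,\infty]\qquad(\mu\in\Phi_s).
\]
The function $\log Q_\mu$ is convex on $V$. It is finite on $\cA^\circ$, where the coefficients of (\ref{model}) are integrable at $0$.

\begin{lem}\label{lem:refl}
Put $k=\ip{\mu}{\alpha_i^\vee}$ and $p=p_i(a)$. If $k=0$, or if $k>0$ and $p>0$, then $Q_{s_i\mu}(\sigma_ia)=p^kQ_\mu(a)$. (We read $p^0=1$.)
\end{lem}

\begin{proof}
If $k=0$, the image of $f_i$ has no $\sv_\mu$-component, and $\ip{\mu}{\sigma_ia}=\ip{\mu}{a}$. So the claim follows from Lemma \ref{lem:model} (iii). Let $k>0$. Then $\ip{s_i\mu}{\sigma_ia}=\ip{\mu}{a}-k$, and (iii) gives
\[
 Y_{\sigma_ia}(u)_{s_i\mu}=\begin{cases}
 p\,Y_a(u)_\mu+u^pY_a(u)_{\mu-\alpha_i}&(k=1)\\
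 p^2Y_a(u)_\mu+p\,u^p\bigl(e_iY_a(u)\bigr)_\mu+u^{2p}Y_a(u)_{-\alpha_i}&(k=2,\ \mu=\alpha_i).\end{cases}
\]
In both cases this equals $p^kZ(u)$, where $Z(u):=\bigl(\exp(u^pe_i/p)Y_a(u)\bigr)_\mu$. Clearly $Z(u)\ge Y_a(u)_\mu$. Keeping only the powers of $e_i$ in the series for $S_a$, we get
\[
 Y_a(u')\ge\exp\bigl((u^p-u'^p)e_i/p\bigr)Y_a(u)\qquad(u'<u)
\]
in each entry. Letting $u'\to0$ gives $Q_\mu(a)\ge Z(u)$. Hence $Z(u)\to Q_\mu(a)$ as $u\to0$.
\end{proof}

Let $R_\mu:=\{b\in R_+\,|\,\ip{\mu}{\bar b}>0\}$. Let $D_\mu\supset\cA^\circ$ be the open convex set on which all $b\in R_\mu$ are positive. We put
\[
 \Pi_\mu(a):=\rsum_{b\in R_\mu}\ip{\mu}{\bar b^\vee}\log b(a)\qquad(a\in D_\mu).
\]

\begin{prop}\label{prop:BM}
The function $G_\mu:=\log Q_\mu+\Pi_\mu$ on $D_\mu$ is a finite constant, independent of $\mu$.
\end{prop}

\begin{proof}
Let $k=\ip{\mu}{\alpha_i^\vee}\ge0$. The map $b\mapsto b\circ\sigma_i$ is a bijection from $R_{s_i\mu}$ onto $R_\mu\setminus\{p_i\}$. Hence $\sigma_iD_\mu\subset D_{s_i\mu}$, and $\Pi_{s_i\mu}(\sigma_ia)$ is $\Pi_\mu(a)$ with the term $k\log p_i(a)$ removed. By Lemma \ref{lem:refl},
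\begin{equation}\label{move}
 G_{s_i\mu}(\sigma_ia)=G_\mu(a)\qquad(a\in D_\mu,\ \ip{\mu}{\alpha_i^\vee}\ge0).
\end{equation}

Choose a closed Weyl chamber $\mathcal C$ containing $\mu$. Then $D_\mu-\mathcal C\subset D_\mu$. Take $\gamma\in L\cap\mathcal C$, and a reduced expression $\sigma_{i_N}\cdots\sigma_{i_1}$ of the translation by $-\gamma$. Each root $b=p_{i_k}\circ\sigma_{i_{k-1}}\cdots\sigma_{i_1}$ is positive, while $b(\,\cdot+\gamma)=b-\ip{\bar b}{\gamma}$ is negative. So $\ip{\bar b}{\gamma}>0$, and therefore
\[
 \ip{s_{i_{k-1}}\cdots s_{i_1}\mu}{\alpha_{i_k}}=\ip{\mu}{\bar b}\ge0 .
\]
We may thus apply (\ref{move}) $N$ times, and we obtain
\begin{equation}\label{per}
 G_\mu(a-\gamma)=G_\mu(a)\qquad(a\in D_\mu,\ \gamma\in L\cap\mathcal C).
\end{equation}

Fix $\gamma_0\in L$ in the interior of $\mathcal C$. By (\ref{per}), we have $G_\mu(a)=\log Q_\mu(a-n\gamma_0)+\Pi_\mu(a-n\gamma_0)$ for all $n\ge0$. The first term is convex in $a$. The Hessian of the second tends to $0$ locally uniformly as $n\to\infty$, by (\ref{lerch}) and because $(\log\Gamma)''(y)\to0$ as $y\to\infty$. Hence $G_\mu:D_\mu\to(-\infty,\infty]$ is convex.

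The cone $\mathcal C$ is the convex hull of $L\cap\mathcal C$, so $G_\mu\le G_\mu(a)$ on $a-\mathcal C$. For $a,a'\in D_\mu$ and large $n$ we have $a'-n\gamma_0\in a-\mathcal C$. Thus $G_\mu(a')\le G_\mu(a)$, and $G_\mu$ is constant. It is finite on $\cA^\circ$. By (\ref{move}), the constants for $\mu$ and $s_i\mu$ agree. Finally, $W$ is transitive on $\Phi_s$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:int}}

Put $p_i=p_i(a)$ and $\beta(t):=\varphi_a+ta$. By (\ref{unif}), $\beta=\beta_0+O(e^{\epsilon t})$ for some $\beta_0\in V$, and $\beta'=O(e^{\epsilon t})$. We regard $\beta$ as a function on the quadrant $u,v>0$ through $t=\log uv$. Then (\ref{toda}) becomes $\beta_{uv}=\sum(uv)^{p_i-1}e^{\ip{\alpha_i}{\beta}}\alpha_i^\vee$. By Lemma \ref{lem:rep}, this is the integrability condition of the system
\begin{equation}\label{lax}
 \partial_uY=-\Bigl(\beta_u+\sum u^{p_i-1}e_i\Bigr)Y,\qquad
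 \partial_vY=-\sum v^{p_i-1}e^{\ip{\alpha_i}{\beta}}f_iY.
\end{equation}
A direct check shows that $Y\mapsto\iota e^{\beta}Y(v,u)$ is an involution of the space of its solutions.

The off-diagonal coefficients in (\ref{lax}) are non-positive. So a solution which is non-negative at $(N,N)$ is non-negative on $(0,N]^2$. We normalize such solutions at $(1,1)$ and let $N\to\infty$ along a subsequence. This yields a non-zero non-negative solution on the whole quadrant. Adding its image under the involution, we get a non-zero non-negative solution with
\begin{equation}\label{sym}
 Y(u,v)=\iota e^{\beta}Y(v,u).
\end{equation}

On bounded sets the coefficients in (\ref{lax}) are $O(u^{\epsilon-1})$ and $O(v^{\epsilon-1})$, respectively. Hence $Y$ extends continuously to the closed quadrant, and vanishes nowhere. Since $\beta_u\to0$ as $v\to0$, the function $Y(u,0)$ solves (\ref{model}). By Lemma \ref{lem:model} (i), $Y(u,0)=cY_a(u)$ with $c>0$. Evaluating (\ref{sym}) at the corner, we obtain $Q_{-\mu}(a)=e^{\ip{\mu}{\beta_0}}Q_\mu(a)$. Proposition \ref{prop:BM} now gives
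\[
 \ip{\mu}{\beta_0}=\Pi_\mu(a)-\Pi_{-\mu}(a)=\ip{\mu}{B(a)}\qquad(\mu\in\Phi_s).
\]
As $\Phi_s$ spans $V$, we have $\beta_0=B(a)$. \qed

\section{The walls}\label{sec:wall}

\subsection{Statement}

Fix $a\in\cA$, and put $J=\{j\,|\,p_j(a)=0\}$. Let $\fl$ be the complex reductive Lie algebra with Cartan subalgebra $V_\C$ and simple roots $\alpha_j$ $(j\in J)$. We extend the inner product of $V$ to an invariant form on $\fl$. In this section $e_j,f_j$ denote Chevalley generators of $\fl$, and $e:=\sum_{j\in J}e_j$, $f:=\sum_{j\in J}f_j$.

In the simply connected group of $\fl$ we put $\dot s_j:=\exp(-e_j)\exp(f_j)\exp(-e_j)$. Let $\dot w_0$ be the product of the $\dot s_j$ along a reduced expression of the longest element $w_0$ of the Weyl group $W_J$. Recall that $\Ad(\dot w_0^{-1})e=-f$. Let $N_\pm$ be the standard unipotent subgroups.

For small $x\in V$ we set
\[
 B_J(x):=\rsum_{b\in R_+,\ b(a)>0}\bar b^\vee\log b(a-x).
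\]
It is analytic. It is also $W_J$-equivariant, because the $\sigma_j$ $(j\in J)$ fix $a$ and permute the index set. If $a-x\in\cA^\circ$, then
\begin{equation}\label{split}
 B(a-x)=B_J(x)+\sum_{\alpha\in\Phi_J^+}\alpha^\vee\log\ip{\alpha}{x}.
\end{equation}

Let $I_1,\ldots,I_\ell$ be homogeneous generators of the invariant polynomials on $\fl$. By Chevalley's theorem they restrict to generators of the $W_J$-invariants on $V_\C$. Write $B_J=\sum c_m\nabla I_m$. In Cramer's rule for $c_m$, the numerator is anti-invariant and the denominator is a non-zero multiple of $\prod_{\alpha\in\Phi_J^+}\alpha$. So the $c_m$ are analytic near $0$. We put
\[
 \widehat B(x):=\sum_mc_m(x)\,\nabla I_m(x+e)\in\fl .
\]
It commutes with $x+e$. The element $\nabla I_m(e)$ has principal degree $\deg I_m-1$. Hence $\widehat B(0)$ is the sum of the central element $B(a)$ and of terms of positive degree.

Let $\lambda\in V$ satisfy $\ip{\lambda}{\alpha_j^\vee}\in\Z_{\ge0}$ for $j\in J$. Such elements span $V$. Let $v_\lambda$ be a highest weight vector of the irreducible $\fl$-module of highest weight $\lambda$. For a group element $g$, let $\Delta_\lambda(g)$ be the coefficient of $v_\lambda$ in $gv_\lambda$. We set
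\[
 \tau_\lambda(t,x):=\Delta_\lambda\Bigl(\exp\bigl(-t(x+e)-\widehat B(x)\bigr)\dot w_0\Bigr).
\]
The function $\tau_\lambda(t,0)$ is a polynomial in $t$.

\begin{thm}\label{thm:wall}
For $0<\epsilon<\min_{i\notin J}p_i(a)$ and any $\lambda$ as above, we have
\[
 \ip{\lambda}{\varphi_a+ta}=-\log\tau_\lambda(t,0)+O(e^{\epsilon t})\qquad(t\to-\infty).
\]
In particular, (\ref{main}) holds with the error $O(|t|^{-1})$.
\end{thm}

\subsection{The open Toda lattice}

The next two lemmas belong to Kostant's theory \cite{Ko2}. We prove them in the normalization that we need. If $\ip{\alpha}{x}\ne0$ for all $\alpha\in\Phi_J^+$, there is a unique $n(x)\in N_+$ with $\Ad(n(x))x=x+e$.

\begin{lem}\label{lem:kostant}
$\Delta_\lambda\bigl(n(x)^{-1}\dot w_0\bigr)=\prod_{\alpha\in\Phi_J^+}\ip{\alpha}{x}^{-\ip{\lambda}{\alpha^\vee}}$.
\end{lem}

\begin{proof}
Put $p=\ip{\alpha_j}{x}$. We have $\Ad(\exp(pf_j))(x+e)=s_jx+e$. So $n(s_jx)^{-1}\exp(pf_j)n(x)$ sends $x$ to $s_jx$, and it lies in the Levi factor of the $j$-th minimal parabolic subgroup. It is therefore equal to its projection to this factor, which is
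\[
 \exp(-e_j/p)\exp(pf_j)\exp(-e_j/p)=\dot s_j\,p^{\alpha_j^\vee}.
\]
The vector $v^-=\dot w_0v_\lambda$ is killed by $f_j$. Hence $n(s_jx)^{-1}v^-=\dot s_jp^{\alpha_j^\vee}n(x)^{-1}v^-$. Iterating along a reduced expression, we get
\[
 n(w_0x)^{-1}v^-=\dot w_0\prod_{\alpha\in\Phi_J^+}\ip{\alpha}{x}^{\alpha^\vee}\,n(x)^{-1}v^- .
\]
The coefficient of $v^-$ on the left is $1$, which gives the claim.
\end{proof}

\begin{lem}\label{lem:open}
Let $x$ be small with $a-x\in\cA^\circ$. For $t\ll0$ there is a $V$-valued solution $\eta$ of $\eta''=\sum_{j\in J}e^{\ip{\alpha_j}{\eta}}\alpha_j^\vee$ such that
\[
 e^{-\ip{\lambda}{\eta(t)}}=\tau_\lambda(t,x)\quad(\forall\lambda),\qquad\eta=tx+B(a-x)+o(1)\quad(t\to-\infty).
\]
\end{lem}

\begin{proof}
Let $g(t)$ be the argument of $\Delta_\lambda$ in the definition of $\tau_\lambda$. By the equivariance of $\nabla I_m$, we have $g=n(x)\exp(-tx-B_J(x))n(x)^{-1}\dot w_0$. As $\ip{\alpha_j}{x}>0$, the highest weight dominates for $t\to-\infty$. Lemma \ref{lem:kostant} and (\ref{split}) give $\tau_\lambda(t,x)\sim e^{-\ip{\lambda}{tx+B(a-x)}}$. So for $t\ll0$ we have a Gauss decomposition $g=n_-e^{-\eta}n_+$, where $\eta$ is real and has the stated behaviour.

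Put $\mathcal L:=\Ad(n_-^{-1})(x+e)$ and $F:=n_-^{-1}n_-'$. From $g'g^{-1}=-(x+e)$ we obtain $\mathcal L=e+\eta'-F$. On the other hand, $\Ad(g^{-1})(x+e)=w_0x-f$, so that $\mathcal L=\Ad(e^{-\eta}n_+)(w_0x-f)$. Comparing the lower triangular parts, we find $F=\sum e^{\ip{\alpha_j}{\eta}}f_j$. The Cartan component of $\mathcal L'=[\mathcal L,F]$ is $\eta''=[e,F]$, which is the required equation.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:wall}}

Let $x$ and $\eta$ be as in Lemma \ref{lem:open}, and continue $\eta$ to its maximal interval of existence. The identity $e^{-\ip{\lambda}{\eta}}=\tau_\lambda(t,x)$ persists by analyticity. Put $\xi:=\varphi_{a-x}+ta-\eta$. By Theorem \ref{thm:int}, $\xi\to0$ as $t\to-\infty$. With $y_i=\ip{\alpha_i}{\varphi_{a-x}}+t$, we have
\[
 \xi''=\sum_{j\in J}e^{y_j}\bigl(1-e^{-\ip{\alpha_j}{\xi}}\bigr)\alpha_j^\vee+\sum_{i\notin J}e^{y_i}\alpha_i^\vee .
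\]
Consider a half line $t<t_1\le-1$ on which $\eta$ exists and $|\xi|<1$. By (\ref{unif}), we have there
\[
 |\xi''|\le k(t)|\xi|+Ce^{\epsilon t},\qquad k(t)\le Ct^{-2},
\]
where $C$ is independent of the small vector $x$. Moreover $k(t)=O(e^{\epsilon_xt})$ for some $\epsilon_x>0$ which depends on $x$.

We integrate twice from $-\infty$. A bound $\xi=O(e^{ct})$ with $c\ge0$ improves to $O(e^{\min(c+\epsilon_x,\epsilon)t})$. After finitely many steps we see that $N(t):=\sup_{t'\le t}e^{-\epsilon t'}|\xi(t')|$ is finite. The same integration then gives
\[
 N(t)\le C\epsilon^{-2}\bigl(t^{-2}N(t)+1\bigr).
\]
Choose $t_0\le-1$, independent of $x$, with $C\epsilon^{-2}t_0^{-2}\le1/2$ and $2C\epsilon^{-2}e^{\epsilon t_0}\le1/2$. Then $|\xi|\le2C\epsilon^{-2}e^{\epsilon t}\le1/2$ for $t<\min(t_0,t_1)$. By continuity, $\eta$ exists and this estimate holds for all $t<t_0$.

Now let $x\to0$. We have $\varphi_{a-x}\to\varphi_a$ by Theorem \ref{thm:class}, and $\tau_\lambda(t,x)\to\tau_\lambda(t,0)$. This proves the first claim.

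For $\alpha\in\Phi_J^+$, the height of the corresponding affine root is $\ip{\alpha}{a}$. We also have $n(a)=\exp(-e)$. By Lemma \ref{lem:kostant} with $x=a$ and by homogeneity, the leading term of the polynomial $\tau_\lambda(t,0)$ is
\[
 e^{-\ip{\lambda}{B(a)}}\Delta_\lambda\bigl(\exp(-te)\dot w_0\bigr)
 =e^{-\ip{\lambda}{B(a)}}\prod_{\alpha\in\Phi_J^+}\Bigl(\frac{-t}{\ip{\alpha}{a}}\Bigr)^{\ip{\lambda}{\alpha^\vee}}.
\]
The second claim follows. \qed

\subsection{Example}\label{sec:ex}

Let us write the result for (\ref{todaA}). Here $\alpha_i$ is the difference of the $i$-th and the $(i-1)$-th unit vectors, $a=(a_i)_{i\in\Z/n\Z}$ with $\sum a_i=0$, and $w_i=-a_i\log|z|+o(\log|z|)$. Put $\theta_i:=i-a_i$ for $i\in\Z$. The condition $a\in\cA$ means that $\theta_i$ is non-decreasing. The positive affine roots are the $\theta_i-\theta_{i'}$ with $i'<i$ and $i'\not\equiv i$ modulo $n$.

Take a maximal run $\theta_{j+1}=\cdots=\theta_{j+m}=\theta$. With $\Gamma_n(y):=n^{y/n}\Gamma(y/n)$, define polynomials $c_i$ in $\log|z|$ by
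\[
 \sum_{i\ge0}c_iy^i=|z|^{-2y}\prod_{k=1}^n\frac{\Gamma_n(\theta-\theta_{j+1-k}+y)}{\Gamma_n(\theta_{j+m+k}-\theta-y)},\qquad c_i=0\quad(i<0).
\]
By (\ref{lerch}), $\exp(-te-\widehat B(0))$ acts on this block as $\sum c_ie^i$. Applying Theorem \ref{thm:wall} to the exterior powers, we get, for $1\le k\le m$,
\[
 \prod_{i=j+m-k+1}^{j+m}|z|^{-2a_i}e^{-2w_i}=\det\bigl(c_{m-k+p-q}\bigr)_{1\le p,q\le k}\cdot\bigl(1+O(|z|^{2\epsilon})\bigr).
\]
For $m=1$ and symmetric weights, this agrees with the formula of \cite{GIL}. For $n=m=2$ and $j=0$, it gives $e^{-2w_2}\sim-2|z|\bigl(\log(|z|/2)+\gamma_E\bigr)$, with Euler's constant $\gamma_E$, as in \cite{MTW}.

\section{The leading term at $\infty$}\label{sec:inf}

\subsection{Statement}

Each twisted equation is the restriction of an untwisted one to the fixed subspace of a diagram automorphism \cite{OT}. So it is enough to consider the untwisted case. Let $G$ be the simply connected simple group with Cartan subalgebra $V_\C$, simple roots $\alpha_1,\ldots,\alpha_\ell$ and highest root $-\alpha_0$. Let $V_1,\ldots,V_\ell$ be its fundamental representations. We put
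\[
 X_i(a):=\Tr\Bigl(\exp\bigl(2\pi\ii\,(a-\rho)/h\bigr);V_i\Bigr).
\]
Let $dX_i$ be the differential of $X_i$ at $a=0$. The Jacobian of the fundamental characters is the Weyl denominator \cite[\S8]{St}, which does not vanish at $\exp(-2\pi\ii\rho/h)$. So there is a unique vector $\Xi(a)$ such that
\[
 dX_i\bigl(\Xi(a)\bigr)=X_i(a)-X_i(0)\qquad(i=1,\ldots,\ell).
\]
It is real, since complex conjugation permutes the $X_i$. Let $H$ be $4$ times the Hessian of $\cU$ at $\varphi_\ast$. The eigenvalues of $\sqrt H$ are called the masses. We set $r:=|z|$ and $\kappa:=(\pi/h)/\sin(\pi/h)$. Note that $1<\kappa\le\pi/2<2$.

\begin{thm}\label{thm:inf}
Let $a\in\cA\setminus\{0\}$. Then $\Xi(a)\ne0$. Let $\nu$ be the smallest mass for which $\Xi(a)$ has a non-zero component. For every $m<2\nu/\kappa$ we have
\[
 \varphi_a=\varphi_\ast+2K_0\bigl(r\sqrt H\bigr)\,\Xi(a)+O(e^{-mr})\qquad(r\to\infty),
\]
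where $K_0$ is the modified Bessel function.
\end{thm}

\subsection{Preliminary}

Fix a compact form of $G$ for which the elements of $V$ are hermitian. Choose root vectors $e_i$ for $\alpha_i$ $(0\le i\le\ell)$ with $[e_i,e_j^\ast]=\delta_{ij}\alpha_i^\vee$. Put $E(\varphi):=\sum e^{\ip{\alpha_i}{\varphi}/2}e_i$ and $E_\ast:=E(\varphi_\ast)$. Then $E_\ast$ is normal, because $[E_\ast,E_\ast^\ast]=\nabla\cU(\varphi_\ast)=0$. With $P:=\exp(2\pi\ii\rho/h)$ and $\omega:=e^{2\pi\ii/h}$, we have $\Ad(P)E=\omega E$.

Let $M_i$ be the norm of $E_\ast$ on $V_i$, and put $\nu_i:=4M_i\sin(\pi/h)$. The next lemma rests on the well known Lie-theoretic description of the masses \cite{Fr}.

\begin{lem}\label{lem:mass}
For each $m$, the forms $dX_i$ with $\nu_i\le m$ are a basis of the annihilator of the sum of the eigenspaces of mass $>m$.
\end{lem}

\begin{proof}
The case $h=2$ is immediate, so let $h>2$. By \cite{Ko1}, the centralizer of $E_\ast$ is a Cartan subalgebra $\mathfrak h'$. The element $P$ acts on it as a Coxeter element $c$, which has $\ell$ orbits of length $h$ on the roots $\gamma$ of $\mathfrak h'$. Moreover $V_\C$ is the fixed space of $\Ad P$. Hence the sums $\zeta_\gamma=\sum_{k=0}^{h-1}\Ad(P)^ke_\gamma$ of root vectors, one for each orbit, form a basis of $V_\C$. Since $H=4\ad(E_\ast^\ast)\ad(E_\ast)$ on $V_\C$, the vector $\zeta_\gamma$ has mass $2|\gamma(E_\ast)|$.

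We have $dX_i(\zeta_\gamma)=2\pi\ii\Tr(P^{-1}e_\gamma;V_i)$. If it is non-zero, then $\gamma=c\mu-\mu$ for a weight $\mu$ of $V_i$. In that case $2|\gamma(E_\ast)|=2|\omega-1|\,|\mu(E_\ast)|\le\nu_i$. So $dX_i$ kills the eigenspaces of mass $>\nu_i$. As the $dX_i$ are independent, it remains to show that the $\nu_i$ are the masses, with multiplicities.

Choose simple roots of $\mathfrak h'$ for which $c$ is the bipartite Coxeter element, and let $\varpi_i$ be the highest weight of $V_i$. The hermitian parts of the $e^{\ii\vartheta}E_\ast$ form a circle in the Coxeter plane. A dihedral subgroup of the Weyl group preserves the circle, and moves any of its points into the dominant chamber \cite[\S3.17]{Hu}. On that chamber $\varpi_i$ is the largest weight of $V_i$. Thus $M_i=|\varpi_i(E_\ast)|$. The roots $(1-c^{-1})\varpi_i$ represent the orbits of $c$ \cite[VI, \S1.11]{Bo}, and the corresponding masses are $2|\omega-1|M_i=\nu_i$.
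\end{proof}

\subsection{A conserved quantity}

Let $\varphi=\varphi_\ast+\delta(r)$ be a radial solution on an annulus. The connection
\[
 d+\bigl(E+\tfrac12\varphi_z\bigr)dz+\bigl(E^\ast-\tfrac12\varphi_{\bar z}\bigr)d\bar z
\]
is flat. If $\Psi(z)$ is a flat section, so is $P^{-1}\Psi(\omega z)$. Along the circle $z=re^{\ii\vartheta}$, flat sections satisfy
\begin{equation}\label{circle}
 \partial_\vartheta\Psi=-\ii\bigl(zE-\bar zE^\ast+\tfrac12r\delta_r\bigr)\Psi .
\end{equation}
Let $U$ be the transport of (\ref{circle}) from $\vartheta=0$ to $2\pi/h$. Then $T_i(r;\delta,\delta_r):=\Tr(P^{-1}U;V_i)$ is independent of $r$ along the solution. For $\varphi_a$ we have $rE\to0$ and $r\delta_r/2\to-a$ as $r\to0$, by (\ref{unif}). Hence $T_i=X_i(a)$ along $\varphi_a$.

Let $L_{i,r}$ be the differential of $T_i(r;\cdot,\cdot)$ at $(0,0)$. Differentiating with respect to the initial data, we see that $L_{i,r}$ is independent of $r$ along the solutions of the linearized equation. For $\delta=2K_0(r\sqrt H)\Xi$ we have $r\delta\to0$ and $r\delta_r/2\to-\Xi$ as $r\to0$. So along this function $L_{i,r}$ equals $dX_i(\Xi)$.

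For $\delta=\delta_r=0$, the coefficient of (\ref{circle}) has norm at most $2rM_i$ on $V_i$, and $(2\pi/h)\cdot2rM_i=\kappa\nu_ir$. Therefore the expansion of $U$ in iterated integrals gives, for $r\ge1$ and $r(|\delta|+|\delta_r|)\le1$,
\begin{equation}\label{born}
 \|L_{i,r}\|\le Cre^{\kappa\nu_ir},\qquad
 \bigl|T_i-X_i(0)-L_{i,r}(\delta,\delta_r)\bigr|\le Cr^2e^{\kappa\nu_ir}(|\delta|+|\delta_r|)^2 .
\end{equation}

\subsection{End of the proof of Theorem \ref{thm:inf}}

The function $\delta=\varphi_a-\varphi_\ast$ satisfies $\delta_{rr}+\delta_r/r=H\delta+O(|\delta|^2)$. Let $\nu'$ be the supremum of the $c$ such that $|\delta|+|\delta_r|=O(e^{-cr})$. It is positive by Theorem \ref{thm:class} and the equation. It is finite by Gronwall's inequality, because $\delta\not\equiv0$.

Take $m$ and $m'$ with $\nu'<m<\kappa m<m'<2\nu'$. By variation of constants, there is $\Xi\in V$ such that
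\[
 \delta=2K_0(r\sqrt H)\,\Xi+O(e^{-m'r}),
\]
and the same holds for the derivatives. By the definition of $\nu'$, we have $\Xi\ne0$, and the smallest mass occurring in $\Xi$ is $\nu'$.

We insert this expansion into (\ref{born}) and let $r\to\infty$. If $\nu_i\le m$, both error terms tend to $0$, and we obtain $X_i(a)-X_i(0)=dX_i(\Xi)$. By Lemma \ref{lem:mass}, $\Xi$ and $\Xi(a)$ have the same components of mass $\le m$. Hence $\Xi(a)\ne0$ and $\nu=\nu'$. Replacing $\Xi$ with $\Xi(a)$ changes the expansion by $O(e^{-mr})$. As $m$ may be arbitrarily close to $2\nu/\kappa$, the theorem is proved. \qed

\end{document}
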